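\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbf K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\D}{Diff}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Discrete actions of compact Lie groups]{Discrete homomorphisms from compact Lie groups to diffeomorphism groups}
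\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact simple Lie group of rank at least two and let $N$ be a closed manifold of any dimension. We describe all group homomorphisms $K\to\D(N)$, with no assumption of continuity or of an invariant measure. The manifold is partitioned into invariant leaves. On each leaf the action is induced by a ring homomorphism from $\R$ to a finite-dimensional algebra $A$, followed by a smooth transitive action of the Lie group $\K(A)$. We deduce the least dimension in which $K$ acts discontinuously, and we classify the discontinuous actions in that dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $K$ be a compact, connected, simply connected simple Lie group with Lie algebra $\fk$. We write $K=\K(\R)$, where $\K$ is an algebraic group over $\Q$ (see \ref{notation}). By a classical theorem of van der Waerden \cite{vdW}, every homomorphism from $K$ to a compact Lie group is continuous.

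This paper is about homomorphisms $\Phi:K\to\D(N)$, where $\D(N)$ is the group of $C^\infty$ diffeomorphisms of a closed connected manifold $N$. Here continuity can fail, because a ring homomorphism $\sigma:\R\to A$ induces a group homomorphism $\sigma:K\to\K(A)$. All algebras and ring homomorphisms are unital unless stated otherwise. The basic examples are these.

\begin{enumerate}
\item \textbf{Field embeddings.} Take a discontinuous embedding $\sigma:\R\to\C$ and let $\K(\C)$ act on a flag manifold, or on its quotient by a cocompact lattice.

\item \textbf{Derivations.} A derivation $\delta$ of $\R$ gives a homomorphism $x\mapsto x+\epsilon\delta(x)$ to $\R[\epsilon]$, where $\epsilon^2=0$. The group $\K(\R[\epsilon])=K\ltimes\fk$ acts conformally on the sphere $\fk\cup\{\infty\}$.

\item \textbf{Families.} Let $\delta_1,\delta_2,\dots$ be the partial derivatives with respect to distinct members of a transcendence basis of $\R$. Each real number is killed by all but finitely many of them. Choose linearly independent $f_j\in C^\infty(S^1)$. Using the derivation $\sum_j f_j(s)\delta_j$ over the point $s$, we get an action on $(\fk\cup\{\infty\})\times S^1$.
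\end{enumerate}

Hurtado \cite{Hur} proved that homomorphisms between the groups of isotopically trivial diffeomorphisms of closed manifolds are continuous. In \cite[\S6.3]{Hur} he asked whether homomorphisms from simple Lie groups to $\D(N)$ always come from standard constructions. His method rests on distorted elements, and a compact group has no unipotent elements to supply them. We answer the question for compact groups of rank at least two. The following terminology is borrowed from Borel and Tits \cite{BT}.

\begin{definition}
An action $\Phi$ of $K$ on a manifold is \emph{standard} if $\Phi=\Psi\circ\sigma$, where $\sigma$ is a ring homomorphism from $\R$ to a finite-dimensional commutative $\R$-algebra $A$, and $\Psi$ is a smooth action of the Lie group $\K(A)$.
\end{definition}

As example (3) suggests, $\sigma$ must be allowed to vary over $N$. Our main theorem says that nothing else can happen.

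\begin{theorem}\label{main}
Suppose that $K$ has rank at least two, and let $\Phi:K\to\D(N)$ be any group homomorphism. There are a commutative $\R$-algebra $A$, a ring homomorphism $\sigma:\R\to A$ whose image spans $A$, and an injective Lie algebra homomorphism $\psi:\fk\otimes_\R A\to\Vect(N)$ with the following properties.
\begin{enumerate}
\item $N$ is partitioned into $\Phi$-invariant connected immersed submanifolds $L$, called leaves, with $T_xL=\{\psi(Y)(x):Y\in\fk\otimes A\}$.
\item On each leaf $L$, the map $\psi$ factors through $\fk\otimes A_L$ for a finite-dimensional quotient $A_L$ of $A$. It integrates to a smooth transitive action $\Psi_L$ of $\K(A_L)$, and
\[
\Phi(k)|_L=\Psi_L(\sigma_L(k))\qquad\text{for all }k\in K,
\]
where $\sigma_L:\R\to A_L$ is induced by $\sigma$.
\item If $\Phi$ has a dense orbit, then $A$ is finite-dimensional and $\Phi$ is standard.
\end{enumerate}
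\end{theorem}

The zero algebra is allowed, and corresponds to fixed points. The theorem puts no bound on $\dim N$. In small dimensions it gives a sharp nonlinear version of van der Waerden's theorem. Let $d(K)$ be the least dimension of a nonzero adjoint orbit of $K$. For example, it is $2n-2$ for $SU(n)$, $4n-2$ for $Sp(n)$, and $2n-4$ for $Spin(n)$ with $n\ge7$.

\begin{theorem}\label{low}
Suppose that $K$ has rank at least two and that $\Phi:K\to\D(N)$ is discontinuous. Then $\dim N\ge d(K)$. If equality holds, then $\Phi$ is smoothly conjugate to the action on a flag manifold of $\K(\C)$ given by a discontinuous embedding $\R\to\C$.
\end{theorem}

Our method does not reach rank one. For $SO(3)$, Hurtado asked specifically about area-preserving actions on the sphere. That question has a short answer from known results, which we record.

\begin{prop}\label{so3}
Every nontrivial homomorphism from $SO(3)$ to the group of area-preserving diffeomorphisms of $S^2$ is smoothly conjugate to the action by rotations.
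\end{prop}

These results should be compared with the linear theory. Abstract homomorphisms of isotropic algebraic groups were studied by Borel and Tits \cite{BT}, representations of Chevalley groups by Rapinchuk \cite{Rap}, and some anisotropic groups by Weisfeiler \cite{Wei}. On the nonlinear side, the Zimmer program gives rigidity for arithmetic subgroups under a bound on the dimension \cite{BFH,GC}, or in the presence of an invariant measure \cite{LM}. Those theorems concern countable groups. They do not determine an action of $K$: examples (2) and (3) agree with a continuous action on every matrix with algebraic entries.

\subsection{Ingredients and main idea of the proof}

The first step is to find a smooth action $\Phi_0$ of $K$ that agrees with $\Phi$ on a dense arithmetic subgroup. The key outside ingredient is a recent preprint of Lee and Miller \cite{LM}, quoted here as Theorem \ref{lm}. It requires an invariant measure. We produce one by working at $\dim N+1$ primes at once, so that there are more primes than Lyapunov exponents. This is an instance of the principle that nonresonance implies invariance, due to Brown, Rodriguez Hertz and Wang \cite{BRHW}. Gonen Cohen \cite{GC} adapted that principle to $p$-adic groups, and also announces there results on actions of groups of rational points.

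The main idea is to compare $\Phi$ and $\Phi_0$ along a maximal torus $T$. The action $\Phi_0$ gives a vector field for each root. We push these fields forward by $\Phi(T)$, about which we know almost nothing. Two independent roots can take arbitrary values on a single element of $T$, and this is enough to compute all brackets of the new fields. They generate a central extension of a Lie algebra $\fk\otimes A$, normalized by all of $\Phi(K)$. The trace identity for $SL_2$ then produces $\sigma$. Finally, since $N$ is finite-dimensional, only a finite-dimensional part of this Lie algebra survives on each leaf.

\subsection{Outline}

Section \ref{tech} constructs $A$ and $\sigma$ from $\Phi_0$. Section \ref{arith} constructs $\Phi_0$, and uses only the notation of Section \ref{tech}. Theorem \ref{main} is proved in Section \ref{pf}, and Theorem \ref{low} and Proposition \ref{so3} in Section \ref{lowdim}. Section \ref{remarks} lists some open questions.

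\section{Main technique}\label{tech}

\subsection{Notation}\label{notation}

Until \ref{sphere}, $K$ has rank at least two. We use the fact that every proper normal subgroup of the abstract group $K$ is central \cite{vdW}. In particular $K$ is perfect. It acts trivially on the circle, since finite groups of orientation-preserving circle diffeomorphisms are cyclic. So we assume $d:=\dim N\ge2$.

Let $\fg=\fk\otimes\C$, with Killing form $\kappa$. Choose a Chevalley basis $X_\alpha,H_\alpha$ such that $\fk$ is spanned by the elements
\[
iH_\alpha,\qquad X_\alpha-X_{-\alpha},\qquad i(X_\alpha+X_{-\alpha}).
\]
Their rational span is the Lie algebra of a simply connected $\Q$-group $\K$ with $\K(\R)=K$. This group splits over $\Q(i)$. If $A$ is a finite-dimensional commutative $\R$-algebra, then $\K(A)$ is the semidirect product of a unipotent group with copies of $K$ and $\K(\C)$. Hence it is connected and simply connected, with Lie algebra $\fk\otimes A$.

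Let $U$ be the unit circle in $\C$, and let $T$ be the maximal torus tangent to the $iH_\alpha$. We view roots as characters $T\to U$. Each root $\alpha$ gives a subgroup $K_\alpha\cong SU(2)$, defined over $\Q$, with maximal torus $T_\alpha=\alpha^\vee(U)$. The sign of the bracket on $\Vect(N)$ is chosen so that a smooth left action induces a Lie algebra homomorphism.

The following lemma is proved in Section \ref{arith}.

\begin{lemma}\label{smooth}
Let $\Phi:K\to\D(N)$ be a homomorphism. There are a prime $p\equiv1\pmod4$, a finite index subgroup $\Lambda$ of $\K(\Z[1/p])$, and a smooth action $\Phi_0$ of $K$ on $N$ such that $\Phi=\Phi_0$ on $\Lambda$.
\end{lemma}

Any such subgroup $\Lambda$ is large. Write $p=m^2+n^2$ and $v=(m+ni)/(m-ni)$. Then $v$ has infinite order and is a unit away from $p$. So every $\K(\Q)$-conjugate of $\alpha^\vee(v)$ has a nontrivial power in $\Lambda$. It follows that $\Lambda$ meets each of $T_\alpha$, $K_\alpha$, $T$ and $K$ in a dense subgroup. This has three consequences.
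\begin{enumerate}
\item[(a)] $\Phi(T)$ commutes with $\Phi_0(T)$.
\item[(b)] If $t\in T$ and $\alpha(t)=1$, then $\Phi(t)$ commutes with $\Phi_0(K_\alpha)$.
\item[(c)] As abstract groups, $K$ is generated by $\Lambda$ and $T$, and $K_\alpha$ is generated by $\Lambda\cap K_\alpha$ and $T_\alpha$.
\end{enumerate}
In (a) and (b), commutation holds on a dense subgroup and passes to the closure. For (c), finitely many $\Lambda$-conjugates of the Lie algebra of $T$ span $\fk$, so the product of the corresponding tori contains a neighborhood of the identity. The same argument applies to $K_\alpha$.

Let $\iota:\fg\to\Vect(N)\otimes\C$ be the complexified differential of $\Phi_0$. The main result of this section is the following.

\begin{lemma}\label{algebra}
There are a commutative $\R$-algebra $A$, an injective linear map $\psi:\fk\otimes A\to\Vect(N)$ with $\psi(X\otimes1)=\iota(X)$, and an antisymmetric bilinear map $c:A\times A\to\Vect(N)$, such that
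\begin{equation}\label{bracket}
[\psi(X\otimes a),\psi(Y\otimes b)]=\psi([X,Y]\otimes ab)+\kappa(X,Y)\,c(a,b).
\end{equation}
The span $\fz$ of the values of $c$ is the center of the Lie algebra $\fh=\psi(\fk\otimes A)\oplus\fz$. Moreover:
\begin{enumerate}
\item $\fh$ is generated by the fields $\Phi(t)_*\iota(X)$, with $t\in T$ and $X\in\fk$;
\item $\fh$ is invariant under $\Phi(K)$ and $\Phi_0(K)$;
\item there is a ring homomorphism $\sigma:\R\to A$, whose image spans $A$, such that $\Phi(k)$ acts on $\fh/\fz=\fk\otimes A$ as $\Ad\sigma(k)$.
\end{enumerate}
\end{lemma}

\subsection{Motivating example}

Let $SU(3)$ act on $\C P^2$ through an automorphism $\sigma$ of $\C$ fixing $i$. Then $\Phi_0$ is the usual action. If $\alpha(t)=u$, then $\Phi(t)$ multiplies the holomorphic part of $\iota(X_\alpha)$ by $\sigma(u)$. Thus $\sigma$ is recorded in the linear relations among the fields $\Phi(t)_*\iota(X_\alpha)$.

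For a general action we introduce a formal symbol $[u]$ in place of $\sigma(u)$, and divide by the linear relations that these fields satisfy. By construction the symbols multiply correctly. The work is to show that they also add correctly.

\subsection{The Lie algebra}\label{liealg}

Let $B$ be the complex group algebra of the abstract group $U$, with basis $[u]$, $u\in U$. For each root $\alpha$ put
\[
E_\alpha([u])=\Phi(t)_*\iota(X_\alpha),\qquad\text{where }t\in T,\ \alpha(t)=u.
\]
By (b) this does not depend on the choice of $t$. Extend $E_\alpha$ linearly to $B$. By (a), $E_\alpha(a)$ has weight $\alpha$ for the action of $\fg$ through $\iota$. Also
\begin{equation}\label{torus}
\Phi(t)_*E_\alpha(a)=E_\alpha([\alpha(t)]a).
\end{equation}

The next two lemmas follow the pattern of the Steinberg presentation for Lie algebras \cite{Kas,BM}. We give direct proofs. Write $[X_\alpha,X_\beta]=N_{\alpha\beta}X_{\alpha+\beta}$.

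\begin{lemma}\label{steinberg}
If $\alpha+\beta\ne0$, then $[E_\alpha(a),E_\beta(b)]=N_{\alpha\beta}E_{\alpha+\beta}(ab)$. The right side is understood to be zero when $\alpha+\beta$ is not a root.
\end{lemma}

\begin{proof}
Suppose first that $\beta\ne\alpha$. Then $(\alpha,\beta):T\to U^2$ is onto. Given $u,v\in U$, choose $t$ with $\alpha(t)=u$ and $\beta(t)=v$. Applying $\Phi(t)_*\iota$ to the formula for $[X_\alpha,X_\beta]$ gives the result for $a=[u]$ and $b=[v]$, which suffices.

If $\beta=\alpha$, write $\alpha=\gamma+\delta$ as a sum of two roots. This is possible because $\alpha$ lies in an irreducible subsystem of rank two. Then $E_\alpha(b)$ is a multiple of $[E_\gamma(b),E_\delta(1)]$. Expand its bracket with $E_\alpha(a)$ by the Jacobi identity. Both terms vanish by the first case, since $\alpha+\gamma\ne\pm\delta$, $\alpha+\delta\ne\pm\gamma$, and $2\alpha$ is not a root.
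\end{proof}

\begin{lemma}\label{current}
For each $a\in B$ there is a unique $\fg$-module map $\psi_a:\fg\to\Vect(N)\otimes\C$ with $\psi_a(X_\alpha)=E_\alpha(a)$ for all $\alpha$. These maps satisfy
\[
[\psi_aX,\psi_bY]=\psi_{ab}[X,Y]+\kappa(X,Y)\,c(a,b),
\]
where the field $c(a,b)$ commutes with every $E_\gamma(e)$, $e\in B$.
\end{lemma}

\begin{proof}
\textbf{Existence.} Let $\theta$ be the highest root and $\beta$ a simple root. Note that $\theta\ne\beta$. By Lemma \ref{steinberg}, $E_\theta(a)$ is killed by $X_\beta$ and by $X_{-\beta}^{\,\theta(H_\beta)+1}$. These are the defining relations of the irreducible module of highest weight $\theta$ \cite[21.4]{Hum}. So there is a unique module map $\psi_a$ with $\psi_a(X_\theta)=E_\theta(a)$.

If $\psi_a(X_\alpha)=E_\alpha(a)$ and $\alpha+\beta$ is a root, where $\beta$ is now any root, then applying $X_\beta$ gives the same equality for $\alpha+\beta$. Distinct roots at an acute angle differ by a root. In an irreducible system of rank at least two, any two roots are joined by a chain of acute angles. Hence the equality holds for all roots.

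\textbf{The bracket.} The map $C(X,Y)=[\psi_aX,\psi_bY]-\psi_{ab}[X,Y]$ is $\fg$-equivariant. It vanishes on $(X_\alpha,X_\beta)$ whenever $\alpha+\beta\ne0$. For $\beta\ne\pm\gamma$, applying $X_\beta$ to $C(X_{-\beta},X_\gamma)=0$ gives
\[
C(H_\beta,X_\gamma)=-C(X_{-\beta},[X_\beta,X_\gamma])=0.
\]
These $H_\beta$ span the Cartan subalgebra, and the same argument applies with the two variables exchanged. So $C$ kills every nonzero weight space of $\fg\otimes\fg$, and its image is a trivial module. Since every invariant bilinear form on $\fg$ is a multiple of $\kappa$, we get $C=\kappa\cdot c(a,b)$.

\textbf{Centrality.} Given $\gamma$, choose $\beta\ne\pm\gamma$. The field $c(a,b)$ is a multiple of $[E_\beta(a),E_{-\beta}(b)]-\psi_{ab}H_\beta$. Expand its bracket with $E_\gamma(e)$ by the Jacobi identity. Each bracket that occurs has total weight $\gamma$ or $\gamma\pm\beta$, so no Killing form term appears. The result is $\psi_{abe}$ applied to
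\[
[X_\beta,[X_{-\beta},X_\gamma]]-[X_{-\beta},[X_\beta,X_\gamma]]-[H_\beta,X_\gamma]=0.\qedhere
\]
\end{proof}

By Lemma \ref{steinberg} and the simplicity of $\fg$, the set $I=\{a:\psi_a=0\}$ is an ideal of $B$. Put $B'=B/I$ and $\psi(X\otimes a)=\psi_a(X)$. Both $\psi$ and $c$ descend to $B'$. Every submodule of $\fg\otimes B'$ has the form $\fg\otimes W$. Therefore $\psi$ is injective on $\fg\otimes B'$, and its image meets the span $\fz_\C$ of the values of $c$ only in zero.

Since $\psi_a(H_\alpha)=[E_\alpha(1),E_{-\alpha}(a)]$, the fields $E_\alpha(a)$ generate the Lie algebra
\[
\fh_\C=\psi(\fg\otimes B')\oplus\fz_\C,
\]
whose center is $\fz_\C$. By \eqref{torus}, $\Phi(T)$ preserves $\fh_\C$. Integrating the $\fg$-action shows that $\Phi_0(k)$ fixes $\fz_\C$ and sends $\psi_a(X)$ to $\psi_a(\Ad(k)X)$. By (c), all of $\Phi(K)$ preserves $\fh_\C$.

We obtain a $B'$-linear action $\rho$ of $K$ on $\fh_\C/\fz_\C=\fg\otimes B'$ by Lie algebra automorphisms. It satisfies
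\begin{equation}\label{rho}
\rho(\lambda)=\Ad\lambda\quad(\lambda\in\Lambda),\qquad
\rho(t)X_\alpha=[\alpha(t)]X_\alpha\quad(t\in T).
\end{equation}

Finally, let $a\mapsto\bar a$ be the antilinear involution of $B$ with $\overline{[u]}=[u^{-1}]$. Conjugation of $\fg$ with respect to $\fk$ sends $X_\alpha$ to $-X_{-\alpha}$. Hence $\overline{\psi_a(X)}=\psi_{\bar a}(\bar X)$ for root vectors, and so for all $X$. The involution therefore descends to $B'$. Let $A$ be its fixed algebra, so that $B'=A\otimes\C$. The real vector fields in $\fh_\C$ form the Lie algebra $\fh$ of Lemma \ref{algebra}. Only part (3) of that lemma remains.

\subsection{Proof of Lemma \ref{algebra}}

Choose a long root $\alpha$ and a root $\beta$ with $\beta(H_\alpha)=-1$. The vectors $X_\beta$ and $X_{\beta+\alpha}$ span the two-dimensional representation of $K_\alpha=SU(2)$. By (c) and \eqref{rho}, the group $\rho(K_\alpha)$ preserves their $B'$-span and acts on it with determinant one. This gives a homomorphism $r:SU(2)\to SL_2(B')$ with
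\[
r(\alpha^\vee(u))=\operatorname{diag}([u]^{-1},[u]).
\]
Put $U_0=\{v:\alpha^\vee(v)\in\Lambda\}$. This is a dense subgroup of $U$ contained in $\Q(i)$, and $[v]=v$ for $v\in U_0$, by \eqref{rho}.

Define $\tau:[-2,2]\to A$ by $\tau(u+u^{-1})=[u]+[u]^{-1}$. Every element of $SU(2)$ is conjugate into $T_\alpha$, so $\tr r(g)=\tau(\tr g)$. The identity
\[
\tr(g)\tr(h)=\tr(gh)+\tr(gh^{-1})
\]
holds in $SL_2$ of any commutative ring. We apply it both in $SU(2)$ and in $SL_2(B')$.

Let $g,h$ range over the elements with traces $x,y\in(-1,1)$. Then $\tr(gh)$ fills the interval with center $xy/2$ and radius $\frac12\sqrt{(4-x^2)(4-y^2)}$. This interval contains $[-1,1]$. Therefore
\begin{equation}\label{functional}
\tau(x)\tau(y)=\tau(z)+\tau(xy-z)\qquad\text{for }x,y,z\in(-1,1).
\end{equation}
Comparing with the case $z=0$ gives $\tau(z)+\tau(z')=\tau(0)+\tau(z+z')$ for $|z|,|z'|<\frac12$. So there is an additive map $\sigma:\R\to A$ with $\tau=\tau(0)+\sigma$ on $(-\frac12,\frac12)$.

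The elements of $U_0$ give infinitely many rationals $x$ in this interval with $\tau(x)=x$. Since $\sigma$ is $\Q$-linear, $\tau(0)=0$ and $\sigma(1)=1$. Now \eqref{functional} with $z=0$ shows that $\sigma$ is multiplicative near zero, and hence everywhere. Thus $\sigma$ is a ring homomorphism. Extend it to $\C\to B'$ by $\sigma(x+iy)=\sigma(x)+i\sigma(y)$.

We claim that $[u]=\sigma(u)$ for all $u\in U$. Let $u$ lie in the open set where $|u+u^{-1}|<\frac12$. Choose $v\in U_0\setminus\{\pm1\}$ such that $uv$ also lies in this set. Then
\[
[u]+[u]^{-1}=\sigma(u)+\sigma(u)^{-1},\qquad
v[u]+v^{-1}[u]^{-1}=v\sigma(u)+v^{-1}\sigma(u)^{-1}.
\]
As $v\ne v^{-1}$, these equations give $[u]=\sigma(u)$. A nonempty open set generates $U$, so the claim follows.

Consequently $\sigma(\R)$ spans $A$. By \eqref{rho}, the homomorphisms $\rho$ and $\Ad\circ\sigma$ agree on $\Lambda$ and on $T$. By (c) they agree on $K$. \qed

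\section{Arithmetic case}\label{arith}

In this section we prove Lemma \ref{smooth}. We will use the following three results. In the last two, $p\equiv1\pmod 4$, so that $\K$ splits over $\Q_p$, and $\Lambda$ is a subgroup of $\K(\Q)$ commensurable with $\K(\Z[1/p])$. It is a cocompact lattice in the higher rank group $\K(\Q_p)$, and so has property (T).

\begin{theorem}[Lee--Miller {\cite[Theorem 1.4]{LM}}]\label{lm}
Let a countable group with property (T) act by $C^\infty$ diffeomorphisms on a closed connected manifold of dimension at least two. Suppose that it preserves a Borel probability measure $\eta$ and an $\eta$-measurable Riemannian metric. Then it preserves a $C^\infty$ Riemannian metric.
\end{theorem}

\begin{theorem}[Zimmer; see {\cite[Theorem 1.4]{FM}}]\label{cocycle}
Consider a $GL_d(\R)$-valued cocycle over an ergodic probability-preserving action of $\Lambda$, bounded for each element of $\Lambda$. It is cohomologous to a cocycle with values in a compact group.
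\end{theorem}

The general statement in \cite{FM} also involves a continuous homomorphism $\K(\Q_p)\to GL_d(\R)$, which here is necessarily trivial.

\begin{theorem}[Margulis {\cite[Chapter VIII, Theorem B]{Mar}}]\label{margulis}
Every homomorphism $\Lambda\to GL_n(\R)$ agrees on a finite index subgroup with a rational representation of $\K$.
\end{theorem}

What we need is an invariant measure.

\begin{lemma}\label{measure}
For some prime $p\equiv1\pmod4$, a finite index subgroup of $\K(\Z[1/p])$ preserves a probability measure on $N$.
\end{lemma}

\subsection{The suspension}

Fix a set $S$ of $d+1$ primes congruent to $1$ modulo $4$. Put $G_p=\K(\Q_p)$ and $G=\prod_{p\in S}G_p$. Since $K$ is compact, $\Gamma=\K(\Z[1/S])$ is a cocompact lattice in $G$. Let
\[
X=(G\times N)/\Gamma,\qquad [g,y]=[g\gamma,\Phi(\gamma)^{-1}y].
\]
This is a compact space, and $G$ acts on it by $h[g,y]=[hg,y]$.

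Fix a compact open subgroup $C=\prod C_p$ of $G$. Choose Riemannian metrics $m_g$ on $N$ with
\[
m_{hg\gamma}=\Phi(\gamma)^*m_g\qquad(h\in C,\ \gamma\in\Gamma).
\]
To do so, choose one metric for each of the finitely many double cosets $Cg\Gamma$, invariant under the finite group $\Gamma\cap g^{-1}Cg$. We write $|\cdot|_g$ and $B_g$ for the norms and balls of $m_g$.

Let $U_p^\pm$ be the unipotent radicals of two opposite Borel subgroups of $G_p$. They generate $G_p$. Choose $a_p$ in the common torus such that conjugation by $a_p$ contracts $U_p^-$ and conjugation by $a_p^{-1}$ contracts $U_p^+$. Let $D\cong\Z^{d+1}$ be the group generated by the $a_p$, and let $P=D\ltimes\prod_pU_p^+$.

Recall Mautner's lemma: in a unitary representation, a vector fixed by $a$ is fixed by every element contracted by $a$. It shows that $D$ acts ergodically on $G/\Gamma$. Since $P$ is solvable, there are $P$-invariant probability measures on $X$ projecting to Haar measure on $G/\Gamma$. Let $\mu$ be an extreme point of this compact convex set. Haar measure is $P$-ergodic, so $\mu$ is $P$-ergodic. By Mautner's lemma again, $\mu$ is $D$-ergodic.

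For $a\in D$ define a continuous function on $X$ by
\[
\ell_a([g,y])=\log^+\max_{0\ne w\in T_yN}\frac{|w|_g}{|w|_{ag}}.
\]
The Oseledets theorem for $\Z^{d+1}$-actions (see \cite{BRHW2}) gives homomorphisms $\chi_1,\dots,\chi_d:D\to\R$, the fiberwise Lyapunov exponents. They satisfy
\begin{equation}\label{lyap}
\lim_{j\to\infty}\frac1j\int\ell_{a^j}\,d\mu\le\max_i|\chi_i(a)|.
\end{equation}

Fix $p\in S$. Choose a compact open subgroup $V$ of $U_p^-\cap C_p$ with $a_pVa_p^{-1}\subset V$, and put $V_k=a_p^{-k}Va_p^k$. These groups increase to $U_p^-$ as $k\to\infty$, and shrink to the identity as $k\to-\infty$. Let $\nu^k$ be the average of $\mu$ over $V_k$. Then
\[
\nu^k\le[V_{k+1}:V_k]\,\nu^{k+1},\qquad a_*\nu^{k+n}=\nu^k,
\]
where $n=n_p(a)$ is the exponent of $a_p$ in $a\in D$. Define the relative entropy
\[
h_p=\int\log\frac{d\nu^0}{d\nu^1}\,d\nu^0\in[0,\infty).
\]

If $h_p=0$, then $\nu^0=\nu^1$, so all the $\nu^k$ are equal. They converge to $\mu$ as $k\to-\infty$. Hence $\mu$ is invariant under $U_p^-$, and therefore under $G_p$.

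The density $d\nu^k/d\nu^{k+1}$ can be chosen $V_k$-invariant. For $k\ge0$, its logarithm thus has the same integral for $\nu^0$ as for $\nu^k$, namely $h_p$. Summing over $k$ gives
\begin{equation}\label{additive}
\int\log\frac{d\nu^0}{d\nu^n}\,d\nu^0=nh_p\qquad(n\ge1).
\end{equation}

\subsection{Main inequality}

The next lemma is a quantitative form of the invariance principle of Ledrappier \cite{Led} and Avila--Viana \cite{AV}. Compare \cite[Theorem B]{GC}.

\begin{lemma}\label{ineq}
If $a\in D$ and $n=n_p(a)\ge1$, then $nh_p\le d\int\ell_a\,d\mu$.
\end{lemma}

\begin{proof}
Let $\nu_g$ and $\nu'_g$ be the conditional measures of $\nu^0$ and $\nu^n$, viewed as measures on $N$ through $y\mapsto[g,y]$. We choose them to depend only on $Vg$. For almost every $g$ we have $\nu_{ag}=\nu'_g$. For $x=[g,y]$ put
\[
F_t(x)=-\log\nu_g(B_g(y,e^{-t})),\qquad
R_t(x)=\log\frac{\nu_g(B_g(y,e^{-t}))}{\nu'_g(B_g(y,e^{-t}))}.
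\]
These functions are $V$-invariant, so their joint distribution is the same for $\mu$ as for $\nu^0$.

For $t\ge0$, each $(N,m_g)$ is covered by at most $C_0e^{dt}$ sets of diameter less than $e^{-t}$. Hence $\nu_g\{F_t>dt+s\}\le C_0e^{-s}$, and
\begin{equation}\label{dimension}
\int(F_t-dt)^+\,d\mu\le C_0 .
\end{equation}
Next, $R_t\le\log[V_n:V]$, and by Besicovitch's differentiation theorem $R_t\to\log(d\nu^0/d\nu^n)$ almost everywhere. For $t_0$ large, Besicovitch's covering theorem gives
\[
\nu_g\Big\{\inf_{t\ge t_0}R_t<-s\Big\}\le C_1e^{-s}.
\]
So $\sup_{t\ge t_0}|R_t|$ is $\mu$-integrable.

Fix $\varepsilon>0$ and put $\ell=\ell_a+\varepsilon$. By uniform continuity there is $t_1\ge t_0+\max\ell$ such that
\[
B_{ag}(y,e^{-t})\subset B_g(y,e^{-t+\ell(x)})\qquad\text{for all $x$ and all }t\ge t_1.
\]
Measuring both balls with $\nu_{ag}=\nu'_g$, we get
\[
F_t(ax)\ge F_{t-\ell(x)}(x)+R_{t-\ell(x)}(x).
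\]
Integrate over $x$ and over $t\in[t_1,t_2]$. The measure $\mu$ is $a$-invariant, and $F_t$ is nonnegative and nondecreasing in $t$. Using \eqref{dimension}, we obtain
\begin{align*}
\int\!\!\int_{t_1}^{t_2}R_{t-\ell}\,dt\,d\mu
&\le\int\!\!\int_{t_1}^{t_2}(F_t-F_{t-\ell})\,dt\,d\mu\\
&\le\int\ell\,F_{t_2}\,d\mu\ \le\ t_2\,d\int\ell\,d\mu+C_0\max\ell .
\end{align*}
Divide by $t_2$ and let $t_2\to\infty$. By dominated convergence and \eqref{additive}, the left side tends to $nh_p$. Now let $\varepsilon\to0$.
\end{proof}

\subsection{Proof of Lemmas \ref{measure} and \ref{smooth}}

A homomorphism $\Z^{d+1}\to\R^d$ cannot be injective with discrete image. So there is a sequence of nontrivial elements $a\in D$ along which all $\chi_i(a)$ tend to zero. After passing to a subsequence and taking inverses, there is a single $p\in S$ with $n_p(a)\ge1$ for all of them. Lemma \ref{ineq}, applied to the powers of $a$, and \eqref{lyap} give
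\[
h_p\le d\max_i|\chi_i(a)|.
\]
Thus $h_p=0$, and $\mu$ is $G_p$-invariant.

The conditional measures of $\mu$ satisfy $\mu_{g\gamma}=\Phi(\gamma)^{-1}_*\mu_g$. Up to a null set, they now depend only on the component of $g$ in $\prod_{q\ne p}G_q$. Their average over $C'=\prod_{q\ne p}C_q$ is a probability measure on $N$ invariant under $\Gamma\cap(G_p\times C')$. This group is commensurable with $\K(\Z[1/p])$, which proves Lemma \ref{measure}.

Let $\Lambda$ be the subgroup given by that lemma, and take an ergodic invariant measure. Theorem \ref{cocycle}, applied to the derivative cocycle, gives a measurable invariant metric. By Theorem \ref{lm}, $\Phi(\Lambda)$ lies in the isometry group of a smooth metric. This is a compact Lie group acting smoothly, and we embed it in some $GL_n(\R)$.

By Theorem \ref{margulis}, after passing to a finite index subgroup, $\Phi|_\Lambda$ extends to a continuous homomorphism $\Phi_0:K\to GL_n(\R)$. Since $\Lambda$ is dense in $K$, the image of $\Phi_0$ lies in the isometry group. This proves Lemma \ref{smooth}. \qed

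\section{Proof of Theorem \ref{main}}\label{pf}

We keep the notation of Section \ref{tech}. Let $\mathcal G$ be the group generated by the conjugates of $\Phi_0(K)$ under $\Phi(K)$. The preimage $\Phi^{-1}(\mathcal G)$ is a normal subgroup of $K$ containing $\Lambda$, so $\Phi(K)\subset\mathcal G$. By (c), $\mathcal G$ is generated by $\Phi(T)$ and $\Phi_0(K)$, and it preserves $\fh$.

By definition, $\mathcal G$ is also generated by the flows of the fields $\Phi(k)_*\iota(X)$, with $k\in K$ and $X\in\fk$. These fields lie in $\fh$ and generate it. In particular $\mathcal G$ fixes each element of $\fz$.

We define the leaves to be the orbits of $\mathcal G$. By Sussmann's orbit theorem \cite{Sus}, each leaf $L$ is a connected immersed submanifold, and its tangent spaces are spanned by the $\mathcal G$-translates of these fields. Hence $T_xL=\{Y(x):Y\in\fh\}$. Let $\fh_L$ be the image of $\fh$ in $\Vect(L)$.

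\begin{lemma}\label{finite}
The Lie algebra $\fh_L$ is finite-dimensional.
\end{lemma}

\begin{proof}
Fix $x\in L$, and let $\fs\subset\fh$ be the subalgebra of fields vanishing at $x$. The subspace
\[
A_1=\{a\in A:\psi(\fk\otimes a)\subset\fs\}
\]
has finite codimension. The brackets $[X,Y]$ with $\kappa(X,Y)=0$ span $\fk$. So \eqref{bracket} gives first $A_1A_1\subset A_1$, and then $c(A_1,A_1)\subset\fs$.

The set $J=\{a\in A_1:aA\subset A_1\}$ is an ideal of $A$. It has finite codimension, being the kernel of the action of $A_1$ on $A/A_1$.

The Jacobi identity and \eqref{bracket} give
\[
c(ab,e)+c(be,a)+c(ea,b)=0.
\]
For $a\in J$, it follows that $c(b,ea)$ vanishes at $x$ whenever $b\in J$ or $e\in J$. Thus $(b,e)\mapsto c(b,ea)(x)$ is a bilinear map from the finite-dimensional space $A/J$ to $T_xN$. Consequently the ideal
\[
J'=\{a\in J:c(A,Aa)\subset\fs\}
\]
has finite codimension in $A$.

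Let $\mathfrak j$ be the span of $\psi(\fk\otimes J')$ and $c(A,J')$. It is an ideal of $\fh$ contained in $\fs$, and it is invariant under $\Phi_0(K)$. Its complexification is the ideal generated by the spaces $E_\alpha(J'\otimes\C)$. So by \eqref{torus} it is also invariant under $\Phi(T)$. Hence $\mathfrak j$ is $\mathcal G$-invariant, and its elements vanish on all of $L$.

Likewise, an element of $\fz$ that vanishes at $x$ vanishes on $L$. The kernel of $\fh\to\fh_L$ therefore has finite codimension.
\end{proof}

This kernel is an ideal, and in particular a $\fk$-submodule. So it is the sum of a subspace of $\fz$ and of $\psi(\fk\otimes I_L)$, for an ideal $I_L$ of $A$. Put $A_L=A/I_L$, and let $\fz_L$ be the image of $\fz$ in $\fh_L$. Then $\fh_L/\fz_L=\fk\otimes A_L$.

By a theorem of Palais \cite{Pal}, a finite-dimensional Lie algebra of vector fields generated by complete fields is the Lie algebra of a connected Lie group of diffeomorphisms. Let $H$ be this group for $\fh_L$. It contains $\mathcal G|_L$, so it acts transitively on $L$ and contains $\Phi(K)|_L$.

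By \eqref{bracket}, $\fh_L$ is perfect. An automorphism of $\fh_L$ that is trivial modulo the center is therefore trivial. It follows that an element of $H$ acting trivially on $\fh_L/\fz_L$ is central in $H$.

\begin{lemma}\label{center}
$\fz=0$.
\end{lemma}

\begin{proof}
It suffices to show that $\fz_L=0$ for every leaf $L$. Fix a root $\alpha$ and put $Z=iH_\alpha$. For $x\in\R$ and a small rational number $q$, define
\[
t=\alpha^\vee\Big(\frac{1+iqx}{1-iqx}\Big)\in T,\qquad b=2\arctan(q\,\sigma_L(x))\in A_L,
\]
where $\arctan$ is given by its power series. Then $\sigma_L(t)=\exp(Z\otimes b)$. By Lemma \ref{algebra}(3), the elements $\Phi(t)|_L$ and $\exp\psi(Z\otimes b)$ of $H$ differ by a central element.

Define $t'$ and $b'$ in the same way from $x'$ and $q'$. Since $t$ and $t'$ commute, so do $\exp\psi(Z\otimes b)$ and $\exp\psi(Z\otimes b')$. By \eqref{bracket}, their commutator is
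\[
\exp\big(\kappa(Z,Z)\,c(b,b')\big).
\]
The exponential map of $H$ is injective near zero, so $c(b,b')=0$ on $L$ for all small $q,q'$. Dividing by $qq'$ and passing to the limit gives $c(\sigma(x),\sigma(x'))=0$ on $L$. As $\sigma(\R)$ spans $A$, we conclude that $\fz_L=0$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. By Lemma \ref{center}, $\psi$ is an injective Lie algebra homomorphism with image $\fh$. This gives (1).

Since $\fh_L=\fk\otimes A_L$ and $\K(A_L)$ is simply connected, $\psi$ integrates to a surjection $\Psi_L:\K(A_L)\to H$. The elements $\Phi(k)|_L$ and $\Psi_L(\sigma_L(k))$ act in the same way on $\fh_L$. So they differ by a homomorphism from $K$ to the center of $H$. This homomorphism is trivial because $K$ is perfect, which gives (2).

If $\Phi$ has a dense orbit, then some leaf $L$ is dense, and $A=A_L$. As $N$ is compact, $\psi$ integrates to an action $\Psi$ of $\K(A)$ on $N$. The equality $\Phi(k)=\Psi(\sigma(k))$ holds on $L$, and hence on $N$. This gives (3). \qed

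\section{Low dimensions}\label{lowdim}

\subsection{Proof of Theorem \ref{low}}

We begin with an estimate. Let $\fl\subset\fk$ be a subalgebra and let $W\subset\fk$ be a nonzero $\fl$-invariant subspace. For $0\ne X\in W$ we have $[\fl,X]\subset W\cap X^\perp$. Therefore
\begin{equation}\label{orbit}
d(K)\le\dim[\fk,X]<\codim\fl+\dim W.
\end{equation}

The identity is the only ring homomorphism $\R\to\R$. So if every $A_L$ is $0$ or $\R$, then $\Phi=\Phi_0$. Since $\Phi$ is discontinuous, we can fix a leaf $L$ with $\dim A_L\ge2$. As $\sigma_L(\R)$ spans $A_L$, there is at most one $\R$-algebra homomorphism $A_L\to\R$. This leaves two cases.

\textbf{Case 1: $A_L$ is local with residue field $\R$.} Let $\mathfrak m\ne0$ be its maximal ideal, and choose $0\ne a\in\mathfrak m$ with $a\mathfrak m=0$. Let $\fs\subset\fk\otimes A_L$ be the stabilizer of a point of $L$, and let $\fl$ be its image in $\fk$.

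The action of $\fk\otimes A_L$ is faithful and transitive, so $\fs$ contains no nonzero ideal. Hence $\fs\cap(\fk\otimes a)=V\otimes a$ for a proper $\fl$-invariant subspace $V$ of $\fk$. By \eqref{orbit} with $W=V^\perp$,
\[
\dim L\ge\codim\fl+\codim V>d(K).
\]

\textbf{Case 2: $A_L$ has a residue field $\C$.} This field lifts to a subalgebra of the corresponding local factor of $A_L$. So $\K(\C)$ acts nontrivially on $L$. The stabilizer of some point is a proper real subalgebra $\fs$ of $\fg$. Codimensions below are real.

If $\fs+i\fs=\fg$, then $\fs\cap i\fs$ is a proper ideal and so is zero. In this situation $\codim\fs=\dim\fk>d(K)$.

Otherwise $\fs$ lies in a maximal proper complex subalgebra $\mathfrak q$, which is semisimple or parabolic \cite[VIII, \S10]{Bou}. If it is semisimple, it is conjugate to $\fl\otimes\C$ for a subalgebra $\fl\subset\fk$. Then \eqref{orbit} with $W=\fl^\perp$ gives $\codim\mathfrak q>d(K)$. If it is parabolic, the flag manifold $\K(\C)/Q$ is diffeomorphic to a nonzero adjoint orbit of $K$, and $\codim\mathfrak q\ge d(K)$.

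In all cases $\dim N\ge d(K)$.

\textbf{Equality.} If $\dim N=d(K)$, we are in the last situation with $\fs=\mathfrak q$. The orbit $\K(\C)/Q$ is then compact and open, so it equals $N$. It remains to check that $A_L=\C$.

The orbits of the unipotent radical of $\K(A_L)$ form a $\K(\C)$-invariant foliation. The estimates above show that $\mathfrak q$ is maximal among proper real subalgebras. So the unipotent radical acts either trivially or transitively. It is not transitive, because homogeneous spaces of connected nilpotent groups are aspherical. Hence $A_L$ is a product of fields.

Any other factor of $\K(A_L)$ commutes with $\K(\C)$. It acts trivially, because $Q$ is its own normalizer. Since $\fk\otimes A_L$ acts faithfully, $A_L=\C$. \qed

\subsection{Proof of Proposition \ref{so3}}\label{sphere}

Since $SO(3)$ is simple, the action preserves orientation. It therefore takes values in the group $\mathcal H$ of Hamiltonian diffeomorphisms of $S^2$, which is closed in $\D(S^2)$ and hence Polish.

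Hofer's metric on $\mathcal H$ is bi-invariant and nondegenerate, and it is continuous for the $C^\infty$ topology. In particular it is separable. K\k{e}dra, Libman and Martin \cite{KLM} used these facts to rule out abstract Hamiltonian actions of noncompact simple groups. Diels and Dowerk \cite{DD} proved that every homomorphism from a compact connected simple Lie group to a separable group with a bi-invariant metric is continuous; see also \cite{PSS}. So our homomorphism is continuous for Hofer's metric.

The inclusion of $\mathcal H$ in its Hofer completion is a continuous injection of Polish spaces. By the Lusin--Souslin theorem it sends Borel sets to Borel sets. Our homomorphism is therefore Borel for the $C^\infty$ topology, and hence continuous \cite[15.1, 9.10]{Kec}. By \cite[Chapter 5]{MZ} it is a smooth action.

A nontrivial orbit of $SO(3)$ has dimension at least two, so the action is transitive. As $S^2$ is simply connected, the stabilizer of a point is a circle. Thus the action is conjugate to the one on $SO(3)/SO(2)$. \qed

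\section{Questions and Remarks}\label{remarks}

\subsection{Rank one}

The assumption on the rank was used twice: for the rigidity theorems of Section \ref{arith}, and for Lemma \ref{steinberg}.

\subsubsection{Question} Does Theorem \ref{main} hold for $SU(2)$? In particular, is every nontrivial action of $SO(3)$ on $S^2$ by diffeomorphisms conjugate to an action by M\"obius transformations?

\subsection{Lower regularity}

Our construction of $A$ uses brackets of vector fields, and has no evident analogue for homeomorphisms. Gonen Cohen \cite{GC2} has also shown that $SL_{n+1}(\Q)$ has many discontinuous actions by homeomorphisms. An argument in that setting may have to use more of $K$ than its rational points from the start.

\subsubsection{Question} Is every action of $K$ by homeomorphisms on a closed manifold of dimension less than $d(K)$ continuous?

\begin{thebibliography}{99}

\bibitem{AV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

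\bibitem{BM} S. Berman and R. Moody, \emph{Lie algebras graded by finite root systems and the intersection matrix algebras of Slodowy}, Invent. Math. 108 (1992).

\bibitem{BT} A. Borel and J. Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. 97 (1973).

\bibitem{Bou} N. Bourbaki, \emph{Lie groups and Lie algebras, Chapters 7--9}, Springer, 2005.

\bibitem{BFH} A. Brown, D. Fisher and S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).

\bibitem{BRHW} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. 196 (2022).

\bibitem{BRHW2} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. 19 (2023).

\bibitem{DD} L. Diels and P. Dowerk, \emph{Invariant automatic continuity for compact connected simple Lie groups}, arXiv:1811.04618.

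\bibitem{FM} D. Fisher and G. Margulis, \emph{Local rigidity for cocycles}, Surveys in Differential Geometry VIII, International Press, 2003.

\bibitem{GC} S. Gonen Cohen, \emph{Rigidity of actions of lattices in split $p$-adic groups and a derivative growth gap}, arXiv:2612.45370.

\bibitem{GC2} S. Gonen Cohen, \emph{Discontinuous actions of rational special linear groups on manifolds}, arXiv:2610.15653.

\bibitem{Hum} J. Humphreys, \emph{Introduction to Lie algebras and representation theory}, Springer, 1972.

\bibitem{Hur} S. Hurtado, \emph{Continuity of discrete homomorphisms of diffeomorphism groups}, Geom. Topol. 19 (2015); arXiv:1307.4447.

\bibitem{Kas} C. Kassel, \emph{K\"ahler differentials and coverings of complex simple Lie algebras extended over a commutative algebra}, J. Pure Appl. Algebra 34 (1984).

\bibitem{Kec} A. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

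\bibitem{KLM} J. K\k{e}dra, A. Libman and B. Martin, \emph{Strong and uniform boundedness of groups}, arXiv:1808.01815.

\bibitem{Led} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem{LM} H. Lee and N. Miller, \emph{Groups with Property (T) and the Zimmer program}, arXiv:2612.17293.

\bibitem{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{Pal} R. Palais, \emph{A global formulation of the Lie theory of transformation groups}, Mem. Amer. Math. Soc. 22 (1957).

\bibitem{PSS} L. Polterovich, Y. Shalom and Z. Shem-Tov, \emph{Norm rigidity for arithmetic and profinite groups}, arXiv:2105.04125.

\bibitem{Rap} I. Rapinchuk, \emph{On linear representations of Chevalley groups over commutative rings}, Proc. Lond. Math. Soc. 102 (2011).

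\bibitem{Sus} H. Sussmann, \emph{Orbits of families of vector fields and integrability of distributions}, Trans. Amer. Math. Soc. 180 (1973).

\bibitem{vdW} B. L. van der Waerden, \emph{Stetigkeitss\"atze f\"ur halbeinfache Liesche Gruppen}, Math. Z. 36 (1933).

\bibitem{Wei} B. Weisfeiler, \emph{On abstract homomorphisms of anisotropic algebraic groups over real-closed fields}, J. Algebra 60 (1979).

\end{thebibliography}

\end{document}
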